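\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\B}{\{0,1\}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\bj}{{\bf j}}

\begin{document}
\title{Cover-Free Families with\\ Quasi-Polynomial Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
An $(n,(r,s))$-cover-free family (CFF) is a set of $n$-bit strings that
exhibits every pattern of weight $r$ on every $d=r+s$ coordinates. For
large $n$ its optimal size is $\binom dr\log n$, up to a polynomial in $d$.
Bshouty and Gabizon constructed almost optimal CFFs in almost linear time,
but their bound exceeds the optimum by a factor exponential in $r$.

We reduce this factor to a quasi-polynomial, for all $r\le s$. Our families
have size
$\binom dr d^{O(1)}r^{O(\log\rho\cdot\log\log r)}\log n$, where
$\rho=\min(r,d/r)$, and are constructed deterministically in $n$ times that
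many steps. When $s-r\le d^{1-\Omega(1)}$ we obtain a polynomial factor. In
particular, we construct $(n,k)$-universal sets of size $2^kk^{O(1)}\log n$
in time $2^kk^{O(1)}n\log n$. This improves the bound
$2^kk^{O(\log k)}\log n$ of Naor, Schulman and Srinivasan.
\end{abstract}

\section{Introduction}

This paper is about how small a cover-free family can be made by a fast
deterministic algorithm. The simplest example comes from group testing.
Suppose that at most $s$ of $n$ samples are contaminated, and that a test
tells us whether a pool of samples contains a contaminated one. If the pools
are fixed in advance, we would like every clean sample to appear in some
pool with no contaminated sample. Now suppose that a test is triggered by a
combination of $r$ samples. We then need, for every $r$ samples and every
$s$ others, a pool that contains the former and avoids the latter.

\subsection{Cover-Free Families}

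A vector $x\in\B^n$ \emph{separates} a pair $(A,B)$ of disjoint subsets of
$[n]$ if it equals $1$ on $A$ and $0$ on $B$.

\begin{definition}[Cover-free family \cite{KS64,SWZ00}]
Let $d=r+s\le n$. An \emph{$(n,(r,s))$-CFF} is a subset of $\B^n$ that
contains a separating vector for every disjoint pair $(A,B)$ with $|A|=r$
and $|B|=s$.
\end{definition}

Such a family also separates all smaller pairs. Complementation exchanges
$r$ and $s$, so we assume $1\le r\le s$. An \emph{$(n,k)$-universal set} is
a subset of $\B^n$ that exhibits all $2^k$ patterns on every $k$ coordinates.

\paragraph{Notation.}
Logarithms are in base $2$, and $\E f$ is the mean of $f$ over its domain.
We write
\[
q=\frac dr,\qquad W=W(r,s)=\frac{d^d}{r^rs^s}.
\]
Independent bits of bias $r/d$ separate a given pair with probability $1/W$.
We have $\binom dr\le W\le(d+1)\binom dr$ and $\log W=\Theta(r\log q)$.

\subsection{Previous Results}

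Let $N(r,s)=d\binom dr/\log\binom dr$. For large $n$, every CFF has size
$\Omega(N(r,s)\log n)$ \cite{SWZ00}, and $O(dW\log n)$ random vectors
suffice. We say that a deterministic construction has \emph{overhead}
$\Lambda$ if it outputs $O(\binom dr\Lambda\log n)$ vectors in time
$O(\binom dr\Lambda\, n\log n)$.

Bshouty \cite{B15} obtained overhead $d\cdot r^{O(r)}$. Fomin, Lokshtanov
and Saurabh \cite{FLS14} obtained $2^{O(d/\log\log d)}$, and Gabizon,
Lokshtanov and Pilipczuk \cite{GLP} obtained $d^{O(1)}2^{O(r)}q^r$. The
closest work is that of Bshouty and Gabizon \cite{BG}. Their main theorem
gives size $N(r,s)^{1+o(1)}\log n$ for all $r$ and $s$, in $n$ times that
many steps; see \cite{DJOOW} for a recent use. The bounds behind this $o(1)$
contain a factor $\varphi^r$ with $\varphi\to\infty$. Thus all of these
bounds on the overhead are at least exponential in $r^{1-o(1)}$.

More is known for balanced patterns. Naor, Schulman and Srinivasan
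\cite{NSS95} constructed universal sets of size $2^kk^{O(\log k)}\log n$ in
linear time. Their method, applied to biased bits, gives overhead
$d^{O(\log d)}$ when $r=\Omega(d)$. We know of no later improvement of their
bound; see \cite{BR} for a recent account.

\subsection{New Results}

Our main result covers all parameters.

\begin{theorem}\label{thm:main}
Let $1\le r\le s$, $d=r+s\le n$ and $\rho=\min(r,d/r)$. An $(n,(r,s))$-CFF
of size at most $M\log n$ can be constructed deterministically in time
$O(Mn\log n)$, where
\[
M=\binom dr\cdot d^{O(1)}\cdot r^{O(\log\rho\,\cdot\,\log\log r)} .
\]
The constants are absolute, and the last factor is $1$ when $r=1$.
\end{theorem}

For growing $r$, this replaces the $o(1)$ in the theorem of \cite{BG} by
$O(\log r\log\log r/r)$. The overhead is polynomial whenever
$\log^2r\log\log r=O(\log d)$. We also obtain polynomial overhead at the
other end of the range.

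\begin{theorem}\label{thm:balanced}
Fix $\eta>0$. If $s-r\le d^{1-\eta}$, then Theorem~\ref{thm:main} holds with
$M=\binom dr d^{O_\eta(1)}$.
\end{theorem}

\begin{theorem}\label{thm:universal}
For $2\le k\le n$, an $(n,k)$-universal set of size $2^kk^{O(1)}\log n$ can
be constructed deterministically in time $2^kk^{O(1)}n\log n$.
\end{theorem}

The table compares the bounds on the overhead at four values of $r$.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
$r$ & Previous bound & This paper\\ \hline
$\log^3d$ & exponential in $\log^3 d$ \cite{BG} & $d^{O(1)}$\\
$\sqrt d$ & exponential in $\sqrt d$ \cite{BG} & $d^{O(\log d\log\log d)}$\\
$d/3$ & $d^{O(\log d)}$, by the method of \cite{NSS95} & $d^{O(\log\log d)}$\\
$d/2$ & $d^{O(\log d)}$ \cite{NSS95} & $d^{O(1)}$\\ \hline
\end{tabular}
\end{center}

We have not optimized the constants, and for very small $r$, such as
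constant $r$, the families of \cite{B15} remain smaller. We leave open
whether polynomial overhead is possible for every $r$.

\section{Applications of the Results}

\subsection{Application to random separation}

A random separation algorithm \cite{CCC} colors its input with two colors,
and succeeds if the coloring is right on an unknown set of $k$ elements.
With fair coins, such a coloring appears after $2^k$ trials on average. By
Theorem~\ref{thm:universal}, $2^kk^{O(1)}\log n$ deterministic trials
suffice, so derandomization costs only a polynomial factor.
Theorems~\ref{thm:main} and~\ref{thm:balanced} apply in the same way to
algorithms that use coins of bias $r/d$.

\subsection{Application to relaxed disjointness constraints}

The algorithms of \cite{GLP} for paths and monomials with bounded
repetitions use \emph{$(t,k)$-minimal separating families}. These are
families of maps $[n]\to[t+1]$ such that, for all disjoint $A,B$ with
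$|A|=t$ and $|B|\le k-t$, some map sends $A$ onto $[t]$ and $B$ to $t+1$. By
\cite[Appendix~B]{BG}, a $(k^2,(t,k-t))$-CFF of size $S$ gives such a family
of size $S\,2^{O(t)}k^{O(1)}\log n$. Theorem~\ref{thm:main} therefore gives
size $(k/t)^t2^{O(t)}k^{O(1)}\log n$, which removes the factor
$(k/t)^{o(t)}$ from the bound in \cite{BG}.

\subsection*{Organization of the paper}

Section~\ref{sec:overview} explains the ideas. Section~\ref{sec:first}
develops the common tools, reduces Theorem~\ref{thm:main} to $s\le2r^4$, and
treats $q\ge r^{1/4}$. Section~\ref{sec:second} treats $q\le r^{1/4}$.
Section~\ref{sec:third} proves Theorems~\ref{thm:balanced}
and~\ref{thm:universal}. Three technical lemmas are proved in the appendix.

\section{Proof Overview}\label{sec:overview}

A greedy algorithm finds a nearly optimal CFF, but it has to examine all
pairs $(A,B)$, and there are too many. The constructions of
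\cite{NSS95,FLS14,GLP,BG} therefore divide the coordinates into buckets,
guess how the pair is distributed among them, and combine families built for
single buckets. Something is lost for every bucket.

We also use buckets, and give each a short random seed. We then fix the
seeds in \emph{rounds}, where one round fixes a few bits of every seed. The
probability of success, as a function of the bits of one round, is a product
of small factors. Up to a constant ratio there are only $W^{O(1)}$ such
products, so the greedy algorithm can handle all of them. It returns a list
in which, for some $j$, the $j$th entry multiplies the probability of
success by at least $j/d^{O(1)}$. A probability cannot exceed $1$, so over
$L$ rounds the product of these indices is at most $Wd^{O(L)}$. We can
afford to try all such tuples of indices. The loss now depends on the number
of rounds rather than the number of buckets.

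The first two constructions are designs of seeds that need few rounds. In
the first, most seed bits matter only to the rare crowded buckets, so many
of them can be fixed together. In the second, seed bits are shared along a
binary tree.

The third construction uses linear algebra. It guesses the bucket sizes only
up to their standard deviation $w$. What remains to be solved in a bucket is
then a subspace of $\FF_2^{3w}$. This takes $O(w^2)$ bits to describe, which
is few enough to treat all buckets in one exhaustive search.

Several ingredients have precedents. Greedy search in a small sample space,
accelerated by splitting, is from \cite{NSS95}, and the use of necklace
splitting for this purpose is from \cite{AMS}. Paying for a likelihood ratio
by a position in a list is the idea of rejection sampling protocols
\cite{HJMR}. Fixing bits in stages while averaging over the rest is familiar
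from pseudorandom generators \cite{GMRTV}. Sharing seed bits to avoid a loss
per bucket appears in \cite{LSWZ}, for data structures with random hash
functions. The matrices of our third construction are binary rank condensers
for coordinate subspaces. For arbitrary subspaces, \cite{CDG} gives lossless
ones over fields larger than the rank.

\section{The First Construction}\label{sec:first}

\subsection{Preliminary Results for the First Construction}\label{sec:prelim}

These results are used in all three constructions.

\begin{lemma}[\cite{AYZ,NSS95}]\label{lem:hash}
In time $d^{O(1)}n\log n$ one can construct $d^{O(1)}\log n$ maps
$[n]\to[d^2]$ such that every $d$-set is mapped injectively by one of them.
\end{lemma}

Composition with these maps extends a CFF or a universal set from $d^2$
coordinates to $n$ coordinates.

For $m$ a power of two, polynomials of degree less than $t$ over a binary
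field give a $t$-wise independent family of at most $(2\max(n,m))^t$ maps
$h:[n]\to[m]$. We call $h^{-1}(i)$ \emph{bucket} $i$, and write
$S_i=S\cap h^{-1}(i)$ for $S\subseteq[n]$. For integers $u\ge t\ge2$,
\begin{align}
\E_h\sum_i\bigl(|S_i|-|S|/m\bigr)^2&\le|S|,\label{eq:var}\\
\Pr_h\bigl[|S_i|\ge u\bigr]\le\binom{|S|}{t}m^{-t}\Big/\binom ut
&\le\Bigl(\frac{e|S|}{mu}\Bigr)^t.\label{eq:tail}
\end{align}

The next three lemmas are proved in the appendix. The first shows that it is
enough to work in time polynomial in the size bound.

\begin{lemma}\label{lem:speed}
Let $c$ be a constant positive integer, $r'=\lceil r/c\rceil$,
$s'=\lceil s/c\rceil$ and $d'=r'+s'$. Suppose that a $(d'^2,(r',s'))$-CFF of
size at most $W(r',s')\Lambda$ can be constructed in time
$(W(r',s')\Lambda)^c$. Then an $(n,(r,s))$-CFF of size at most $M\log n$ can
be constructed in time $O(Mn\log n)$, where $M=W(r,s)\Lambda^cd^{O(1)}$. The
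same holds for universal sets, with $k$, $\lceil k/c\rceil$ and $2^k$ in the
roles of $d$, $d'$ and $W(r,s)$.
\end{lemma}

\begin{lemma}\label{lem:reduce}
If $s>2r^4$, there is $s'\in[r^2,2r^2]$ such that a $(d^2,(r,s'))$-CFF of
size at most $W(r,s')\Lambda$ yields a $(d^2,(r,s))$-CFF of size at most
$W(r,s)\Lambda d^{O(1)}$, in time polynomial in the latter bound.
\end{lemma}

\begin{lemma}\label{lem:sparse}
Let $\cG$ be a set of functions $\Omega\to[0,1]$ given by tables of
rationals. Let $0<\delta\le1$, and let $N\ge4\delta^{-2}\ln|\cG|$ be a
positive integer. In time polynomial in $N$ and the input size, one can find
$\omega_1,\dots,\omega_N\in\Omega$ with
$\frac1N\sum_jg(\omega_j)\ge\E g-\delta$ for all $g\in\cG$.
\end{lemma}

We now construct the lists described in the overview.

\begin{lemma}\label{lem:list}
Let $\cG$ be a set of nonnegative functions on $\Omega$ given by tables,
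with $|\cG|,|\Omega|\le2^D$ and $D\ge1$. In polynomial time one can find a
list $Y(1),Y(2),\dots$ of $2^{O(D)}$ points of $\Omega$ such that every
$g\in\cG$ has an index $j$ with
\[ g(Y(j))\ge j\cdot\E g\,/\,O(D^2). \]
\end{lemma}

\begin{proof}
Let $N=|\Omega|$ and $u=\lfloor\ln|\cG|\rfloor+1$. Sort the values of $g$ as
$g_1\ge\dots\ge g_N$. Since $\sum_tg_t\le(1+\ln N)\max_ttg_t$, some $t$
satisfies $tg_t\ge N\,\E g/(1+\ln N)$. Let $T_g$ consist of the $t$ points
with the largest values.

For each $a=0,\dots,\lceil\log N\rceil$, greedily choose $2^au$ points that
hit all sets $T_g$ of density at least $2^{-a}$. This is possible because
each step can hit a $2^{-a}$ fraction of the remaining sets. List these
points in order of increasing $a$. A set $T_g$ of size $t$ is hit at an
index $j\le4uN/t$, and there $g(Y(j))\ge g_t\ge j\,\E g/(4u(1+\ln N))$.\qed
\end{proof}

Consider a collection of functions $F$ from bit strings $y$ to $[0,1]$. Cut
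the string into blocks $y^1,\dots,y^L$, one for each \emph{round}. The
\emph{marginals} of round $\nu$ are the functions
\[ z\mapsto\E\,[F\mid y^1,\dots,y^{\nu-1},\,y^\nu=z], \]
for all $F$ in the collection and all values of the earlier blocks.

Call a round \emph{cheap} if its block has $O(\log W)$ bits and, in time
$W^{O(1)}$, we can tabulate a set $\cG$ of nonnegative functions with the
following property: every marginal $f$ satisfies
$\alpha g\le f\le3\alpha g$ for some $g\in\cG$ and $\alpha\ge0$. The implied
constants must not depend on the round. For a tuple $\bj=(j_1,\dots,j_L)$ of
positive integers, write $|\bj|=j_1\cdots j_L$.

\begin{lemma}\label{lem:chain}
Suppose all $L$ rounds are cheap. In time $LW^{O(1)}$ one can find lists
$Y_1,\dots,Y_L$ with the following properties, where $\Gamma=O(d^2)$ and
$Y(\bj)=(Y_1(j_1),\dots,Y_L(j_L))$.
\begin{enumerate}
\item Every $F$ has a tuple $\bj$ with $F(Y(\bj))\ge|\bj|\cdot\E F/\Gamma^L$.
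\item For every $X$, at most $X\Gamma^L$ tuples have $|\bj|\le X$.
\end{enumerate}
In particular, we can enumerate at most $4W\Gamma^{2L}$ strings such that
every Boolean $F$ in the collection with $\E F\ge1/(4W)$ equals $1$ on one
of them.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:list} to the set $\cG$ of each round, with
$D=O(\log W)=O(d)$. Every marginal $f$ of round $\nu$ then has an index $j$
with $f(Y_\nu(j))\ge j\,\E f/\Gamma$. Choose these indices in turn. The
first marginal has mean $\E F$, and the mean of each later one is the value
just attained by its predecessor. Multiplying the inequalities gives the
first claim.

Each list has length $W^{O(1)}$, so $\sum_\bj1/|\bj|\le O(\log W)^L\le
\Gamma^L$. This gives the second claim. For the last statement, $F\le1$
forces $|\bj|\le4W\Gamma^L$ in the first claim. These tuples can be
enumerated by depth-first search.\qed
\end{proof}

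\begin{lemma}\label{lem:cheap}
Suppose a block has at most $mb$ bits, where $m\le d^2$, and each of its
marginals is a product of $m$ factors with values in $\{0\}\cup[4^{-d},1]$.
Suppose that each factor reads a prescribed set of at most $b$ bits. Call a
factor \emph{flat} if its maximum is at most $1+1/m$ times its minimum. The
round is cheap in either of the following cases.
\begin{enumerate}
\item[(a)] Each marginal has at most $a$ factors that are not flat, and
$mb+a2^b\log d=O(\log W)$.
\item[(b)] All values of the factors are multiples of $2^{-v}$, where
$v\ge1$ and $m2^bv=O(\log W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a), replace each flat factor by its minimum, and round the nonzero
values of the other factors down to powers of $1+1/m$. This changes the
product by a ratio of at most $(1+1/m)^m<3$. Up to a scalar, there are at
most $2^m(d^{O(1)})^{a2^b}=W^{O(1)}$ possible results. In case (b) there are
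at most $(2^v+1)^{m2^b}=W^{O(1)}$ possible products.\qed
\end{proof}

In our applications each factor is an average, over at most $d$ bits, of a
function with values in $\{0\}\cup[2^{-d},1]$. So the condition on the range
of values always holds.

\subsection{Construction I}\label{sec:constI}

To prove Theorem~\ref{thm:main}, it suffices to treat
\[ n=d^2,\qquad s\le2r^4, \]
and to construct a CFF of size $Wr^{O(\log\rho\log\log r)}$ in time
polynomial in this bound. Indeed, Lemmas~\ref{lem:hash} and~\ref{lem:reduce}
then cover all $s$, with an extra factor $d^{O(1)}$. Lemma~\ref{lem:speed}
gives the theorem, since it replaces $r$ by $r'\le r$ and $q$ by
$d'/r'\le q+1$. We may assume that $r$ exceeds a large constant, for
otherwise $n$ is bounded and we output all vectors. Note that
$\log d=\Theta(\log r)$.

Fix a field $\FF$ with $d^3\le|\FF|=2^\lambda<2d^3$, and regard $[n]$ as a
subset of $\FF$. Fix $R\subseteq\FF$ of density $p\in[r/d,\,r/d+d^{-3}]$.
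Then
\begin{equation}\label{eq:p}
\frac1q\le p\le\frac3{2q}\le\frac34,\qquad 1-p\ge e^{-2p},\qquad
p^r(1-p)^s\ge\frac1{2W}.
\end{equation}
For the rest of this section assume $q\ge r^{1/4}$, so that
$\log W=\Theta(r\log r)$.

\paragraph{Buckets.}
Let $m\in[r,2r)$ be a power of two, and let $J=\lceil\log r\rceil+3$. Take
$h:[n]\to[m]$ from a $J$-wise independent family. Fix a pair $(A,B)$, and
put $r_i=|A_i|$ and $s_i=|B_i|$.

\begin{lemma}\label{lem:loads}
For some $h$, every bucket has $r_i<J$ and $s_i\le8qJ$, and for each
$1\le t\le J$ at most $a_t=4m2^t/t!$ buckets have $r_i\ge t$.
\end{lemma}

\begin{proof}
The expected number of buckets with $r_i\ge t$ is at most
$m\binom rtm^{-t}\le m/t!$. By Markov's inequality, the last condition fails
with probability at most $\sum_{t\ge1}2^{-t-2}=1/4$. It implies $r_i<J$,
because $a_J<1$. By (\ref{eq:tail}), some $s_i$ exceeds $8qJ$ with
probability at most $m2^{-J}\le1/4$.\qed
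\end{proof}

\paragraph{Seeds.}
We use the extractors of Guruswami, Umans and Vadhan \cite{GUV} as samplers,
following \cite{Z97}. For all $\mu$ and $\delta$ they give a polynomial-time
map
\[
{\rm Ext}:\B^{3\mu}\times\B^\sigma\to\B^\mu,\qquad\sigma=O(\log(\mu/\delta)),
\]
whose output is $\delta$-close to uniform whenever the first input has
min-entropy at least $2\mu$ and the second is independent and uniform. Hence
for every $g:\B^\mu\to[0,1]$, all but a $2^{1-\mu}$ fraction of the strings
$\xi\in\B^{3\mu}$ satisfy
\begin{equation}\label{eq:sampler}
\bigl|\E_z\,g({\rm Ext}(\xi,z))-\E g\bigr|\le\delta .
\end{equation}
Otherwise $2^{2\mu}$ strings would err in the same direction, and the uniform
distribution on them would contradict the extractor property.

Take $\mu=100J\lambda$ and $\delta=e^{-24J}/(6m)$, so that
$\sigma=O(\log r)$. Read ${\rm Ext}(\xi,z)$ as a polynomial $\Psi_{\xi,z}$
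over $\FF$ of degree less than $100J$. The seed of bucket $i$ consists of
$z_i\in\B^\sigma$ and $y_{i,1},\dots,y_{i,J}\in\FF$. Given $h$, $\xi$ and
the seeds, define $x\in\B^n$ by
\begin{equation}\label{eq:xI}
x_u=1\iff\Psi_{\xi,z_i}(u)+\sum_{t=1}^Jy_{i,t}u^{t-1}\in R,\qquad i=h(u).
\end{equation}
Let $F_i$ be the indicator that $x$ separates $(A_i,B_i)$.

\begin{lemma}\label{lem:flat}
Let $h$ be as in Lemma~\ref{lem:loads}. There is $\xi$ such that, for every
$i$ and every value of $(y_{i,t})_{t>r_i}$, the mean of $F_i$ over the rest
of the seed lies in $(1\pm\frac1{3m})\,p^{r_i}(1-p)^{s_i}$.
\end{lemma}

\begin{proof}
Fix $i$ and $(y_{i,t})_{t>r_i}$. Put an arbitrary polynomial $\Psi$ of degree
less than $100J$ in place of $\Psi_{\xi,z_i}$, and let
\[ g(\Psi)=p^{-r_i}\Pr_{y_{i,1},\dots,y_{i,r_i}}[F_i=1]. \]
These $r_i$ coefficients make the values on $A_i$ independent and uniform,
so $0\le g\le1$.

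For uniform $\Psi$, the polynomial in (\ref{eq:xI}) is uniform. Thus $\E g$
is the probability that its values on $B_i$ avoid $R$, given that its values
on $A_i$ lie in $R$. Under this conditioning the values on $B_i$ are
$99J$-wise independent and uniform. Also $ps_i\le12J$. The Bonferroni
inequalities give
\[
|\E g-(1-p)^{s_i}|\le\binom{s_i}{99J}p^{99J}\le(12e/99)^{99J}\le\delta .
\]
There are at most $m2^{J\lambda}<2^{\mu-1}$ functions $g$, so one $\xi$
satisfies (\ref{eq:sampler}) for all of them. The total error is at most
$2\delta$, and $2\delta\le(1-p)^{s_i}/(3m)$ by (\ref{eq:p}).\qed
\end{proof}

For such $h$ and $\xi$, the function $F=\prod_iF_i$ has
$\E F\ge(1-\frac1{3m})^m/(2W)\ge1/(4W)$. Apply Lemma~\ref{lem:chain} to the
collection of these functions, one for each pair, with the rounds specified
below. Output the vector (\ref{eq:xI}) for every $h$, every $\xi$, and every
string of seeds enumerated by that lemma. This is a CFF.

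\subsection{Size of Construction I}

For $t=J,J-1,\dots,1$, fix the coefficients $y_{1,t},\dots,y_{m,t}$, taking
up to
\[
b_t=\min\bigl\{\lambda,\ \max\{1,\lfloor\log(t!/2^t)\rfloor\}\bigr\}
\]
bits from each of them per round. Then fix the $z_i$, taking one bit from
each per round. Every marginal is a product with one factor per bucket.

In a round for the $t$th coefficients, the factor of a bucket with $r_i<t$
is an average of the means in Lemma~\ref{lem:flat}. It is therefore flat, as
$(3m+1)/(3m-1)\le1+1/m$. So at most $a_t$ factors are not flat. Since
$a_t2^{b_t}=O(r)$ and $mb_t=O(r\log r)$, the round is cheap by
Lemma~\ref{lem:cheap}(a). The rounds for the $z_i$ are cheap by the same
lemma, with $a=m$ and $b=1$. The number of rounds is
\[
L=\sigma+\sum_{t\le J}\Bigl\lceil\frac\lambda{b_t}\Bigr\rceil
=O\Bigl(\log r+\sum_{t\le J}\frac{\log r}{t\log(2t)}\Bigr)
=O(\log r\log\log\log r).
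\]
There are $r^{O(\log r)}$ choices of $h$ and $\xi$. So the family has size
\[ W\cdot r^{O(\log r\log\log\log r)}, \]
and is constructed in time polynomial in this bound. Here
$\log\rho=\Theta(\log r)$, so the bound is slightly better than required.

\section{The Second Construction}\label{sec:second}

We keep the reductions and the notation $\FF,R,p$ from the start of
Section~\ref{sec:constI}, and now assume $q\le r^{1/4}$. When $q$ is small,
a cheap round cannot describe $r$ factors with $\log r$ bits of precision
each. We arrange the seeds in trees. Near the leaves there are many factors,
but their values have few digits. Near the roots there are few factors.

\subsection{Preliminary Results for the Second Construction}

Let $m=2^H\in[\sqrt r,2\sqrt r)$, $\gamma=\lceil\log q\rceil+1$ and
$\beta=25\gamma$. Call a pair $(A',B')$ \emph{small} if $|A'|\le3m$ and
$|B'|\le3qm$.

Consider the complete binary tree with $m$ leaves. A \emph{labeling} $y$
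gives each node $\beta$ bits. Write $y[v]$ for the concatenation of the
labels on the path from the root to $v$. A \emph{table} is a pair
$\omega=(\pi,\Phi)$ of maps
\[
\pi:[n]\to\{\mbox{leaves}\},\qquad\Phi:[n]\times\B^{(H+1)\beta}\to\FF ,
\]
drawn independently from $\lceil12qm\rceil$-wise independent families. A
table and a labeling define a vector $x(\omega,y)$ by
\[ x(\omega,y)_u=1\iff\Phi(u,y[\pi(u)])\in R. \]

\begin{lemma}\label{lem:tree}
In time $2^{O(r)}$ one can find tables $\omega_z$, indexed by
$z\in\B^\sigma$ with $\sigma=O(\log r)$, such that every small pair satisfies
\[
\Pr_{z,y}\bigl[x(\omega_z,y)\mbox{ separates }(A',B')\bigr]
\ge(1-4/r)\,p^{|A'|}(1-p)^{|B'|}.
\]
\end{lemma}

\begin{proof}
Fix a small pair. Let $Z(\omega)$ be the fraction of labelings that separate
it, divided by $p^{|A'|}(1-p)^{|B'|}$. For every $\pi$ we have $\E_\Phi Z=1$.
We will bound the second moment for most $\pi$.

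Put $c_u=\log\frac1p$ for $u\in A'$ and $c_u=\log\frac1{1-p}$ for $u\in B'$.
By (\ref{eq:p}), all $c_u$ are at most $\gamma$, and $c_u\le5/q$ on $B'$.
As $\gamma\ge2$, we get $\sum_uc_u\le3m\gamma+15m\le11m\gamma$.

A \emph{subtree} is a set $\tau$ of nodes, possibly empty, that is closed
under taking ancestors. There are at most $4^t$ subtrees with $t$ nodes, by
the Catalan bound. Put $c(\tau)=\sum_{u:\pi(u)\in\tau}c_u$. Call $\pi$
\emph{good} if $c(\tau)\le(\beta-3)|\tau|$ for every subtree. Since
$2^x\le1+x$ on $[0,1]$,
\[
\E_\pi\,2^{c(\tau)/\gamma}\le
\prod_u\Bigl(1+\frac{|\tau|}m\cdot\frac{c_u}\gamma\Bigr)
\le e^{11|\tau|}\le2^{16|\tau|}.
\]
We have $(\beta-3)/\gamma\ge23$, so a given $\tau$ violates the condition
with probability at most $2^{-7|\tau|}$. A violating subtree contains a
leaf, and so has more than $H$ nodes. Thus $\pi$ is good except with
probability $\sum_{t>H}2^{-5t}\le1/r$.

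For labelings $y,y'$, the set $\tau(y,y')=\{v:y[v]=y'[v]\}$ is a subtree. For
random $y,y'$ it equals a given $\tau$ with probability at most
$2^{-\beta|\tau|}$. Element $u$ reads the same entry of $\Phi$ under both
labelings exactly when $\pi(u)\in\tau(y,y')$. All other entries read are
distinct. For good $\pi$ it follows that
\[
\E_\Phi Z^2=\E_{y,y'}\,2^{c(\tau(y,y'))}\le\sum_{t\ge0}4^t2^{-3t}=2 .
\]
Using $\min(Z,r)\ge Z-Z^2/r$, we obtain
$\E_\omega\min(Z,r)\ge(1-1/r)(1-2/r)\ge1-3/r$.

Apply Lemma~\ref{lem:sparse} to the functions $\min(Z,r)/r$, one for each
small pair, with $\delta=r^{-2}$ and $N=r^{O(1)}$ a power of two. The numbers
of tables, labelings and small pairs are all
$2^{O(qm\log^2r)}\le2^{O(r)}$, which bounds the time.\qed
\end{proof}

\subsection{Construction II}

Take $h:[n]\to[m]$ from a pairwise independent family, and fix $(A,B)$. By
(\ref{eq:var}) and Markov's inequality, some $h$ satisfies
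\[
|A_i|\le r/m+\sqrt{3r}\le3m,\qquad|B_i|\le s/m+\sqrt{3s}\le3qm
\]
for all $i$. The seed of bucket $i$ is an index $z_i\in\B^\sigma$ together
with a labeling $y_i$ of its own copy of the tree. Let $x$ agree with
$x(\omega_{z_i},y_i)$ on bucket $i$.

Let $F$ be the indicator that $x$ separates $(A,B)$. For the above $h$,
Lemma~\ref{lem:tree} gives $\E F\ge(1-4/r)^m/(2W)\ge1/(4W)$. We obtain a CFF
by outputting $x$ for every $h$ and every string of seeds enumerated by
Lemma~\ref{lem:chain}, with the following rounds.

\subsection{Size of Construction II}

First fix the $z_i$, taking up to $b=\lfloor\frac14\log r\rfloor$ bits from
each per round. There are $O(1)$ such rounds. They are cheap by
Lemma~\ref{lem:cheap}(a), since $m2^b\log d=O(r)$.

Then fix the labelings from the roots down. Leaves have height $0$. Give the
bits of a node of height $\ell$ the \emph{positions}
$\ell\beta+1,\dots,(\ell+1)\beta$. Starting from $t=0$, cut the positions
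into consecutive intervals $(t,t+b]$, where
\[
\ell=\lfloor t/\beta\rfloor,\qquad
b=\begin{cases}1&\mbox{if }\ell<2\log\log r,\\
\lfloor\ell/2\rfloor&\mbox{otherwise,}\end{cases}
\]
and truncate the last interval at $(H+1)\beta$. One round fixes, in all
trees, the bits whose positions lie in one interval. The intervals are taken
in decreasing order.

Consider the round for $(t,t+b]$. Its bits lie at heights at least $\ell$,
and the bits of later rounds lie at heights at most $\ell$. So each marginal
is a product over the $m^2/2^\ell\le4r/2^\ell$ nodes $v$ of height $\ell$.
The factor of $v$ is the conditional probability that $x$ is correct on the
elements of $A\cup B$ sent to leaves below $v$. It reads only the at most
$b$ bits of the block on the path from the root to $v$. It averages a
Boolean function over fewer than $2^{\ell+1}\beta$ bits, so its values are
multiples of $2^{-2^{\ell+1}\beta}$.

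If $\ell<2\log\log r$, the round is cheap by Lemma~\ref{lem:cheap}(b), because
\[ (4r/2^\ell)\cdot2\cdot2^{\ell+1}\beta=O(r\log q). \]
There are $O(\beta\log\log r)$ such rounds. Otherwise the round is cheap by
Lemma~\ref{lem:cheap}(a), because
\[ (4r/2^\ell)\cdot2^{\ell/2}\log d=O(r). \]
Each interval of this second kind multiplies $t$ by $1+\Omega(1/\beta)$,
except possibly the last, and $\beta\le t\le(H+1)\beta$. So there are
$O(\beta\log H)$ of them.

Altogether $L=O(\log q\log\log r)$. There are $d^{O(1)}$ choices of $h$, so
the family has size
\[ W\cdot r^{O(\log q\log\log r)}, \]
and is constructed in time polynomial in this bound. Here $\rho=q$. This
completes the proof of Theorem~\ref{thm:main}.

\section{The Third Construction}\label{sec:third}

We first construct universal sets, and then use them for nearly balanced
CFFs. By Lemma~\ref{lem:speed}, Theorem~\ref{thm:universal} follows if, for
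large $k$ and $n=k^2$, we can construct a universal set of size $2^kk^{O(1)}$
in time $2^{O(k)}$.

\subsection{Preliminary Results for the Third Construction}

All matrices are over $\FF_2$. For a uniformly random Toeplitz matrix $T$,
the vectors $Tv$ and $v'T$ are each uniform for all nonzero $v$ and $v'$.
Let $m\in[\log k,2\log k)$ be a power of two, and put
\[ w=\bigl\lceil\sqrt{k/m}\,\bigr\rceil,\qquad k_0=\lfloor2k/m\rfloor . \]
Let $S'\subseteq[n]$ with $w\le|S'|\le k_0$. A $(k_0+2w)\times n$ matrix is
\emph{good} for $S'$ if, restricted to the columns in $S'$, its first
$|S'|-w$ rows are independent and its first $|S'|+w$ rows have rank $|S'|$.

\begin{lemma}\label{lem:local}
In time $2^{O(k)}$ one can find $k^{O(1)}$ matrices such that, for any $m$
such sets $S'$, one of the matrices is good for all of them.
\end{lemma}

\begin{proof}
Regard $[n]$ as a subset of a binary field of size $O(k^2)$. Let column $u$
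of $V$ be $(1,u,\dots,u^{k_0-1})$, written in bits. Then $V$ has $O(k)$ rows,
and any $k_0$ of its columns are independent. Consider $TV$, where $T$ is a
random Toeplitz matrix with $k_0+2w$ rows, and restrict it to $S'$.

Each nonzero combination of the first $|S'|-w$ rows vanishes with
probability $2^{-|S'|}$. Each nonzero vector lies in the kernel of the first
$|S'|+w$ rows with probability $2^{-|S'|-w}$. So $TV$ is good for $S'$
except with probability $2^{1-w}$.

There are $2^{O(k)}$ matrices $T$ and $2^{O(k)}$ sets $S'$. Apply
Lemma~\ref{lem:sparse} with $\delta=1/(2m)$. For each $S'$, the fraction of
the resulting matrices that are not good is at most
$2^{1-w}+1/(2m)<1/m$.\qed
\end{proof}

\begin{lemma}\label{lem:global}
For each $t\le k$, one can find in time $2^{O(k)}$ a set of $O(k)$ matrices
of order $(t+1)\times3wm$ with the following property. For all subspaces
$U_1,\dots,U_m\subseteq\FF_2^{3w}$ of total dimension $t$, one of the
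matrices is injective on $U_1\oplus\dots\oplus U_m$.
\end{lemma}

\begin{proof}
There are at most $2^{9w^2m}=2^{O(k)}$ such sums. A random Toeplitz matrix
is injective on a given sum with probability at least $1/2$. Apply
Lemma~\ref{lem:sparse} with $\delta=1/4$.\qed
\end{proof}

\subsection{Construction III}

Fix a $k$-set $S$. We make four choices that lead to a matrix with $k+1$
rows whose columns in $S$ are independent.

\begin{enumerate}
\item Choose $h:[n]\to[m]$ from a pairwise independent family so that the
numbers $k_i=|S_i|$ satisfy $\sum_i(k_i-k/m)^2\le k$. This is possible by
(\ref{eq:var}). Since $k$ is large, $2w\le k_i\le k_0$.
\item Choose a matrix $G$ from Lemma~\ref{lem:local} that is good for
$S_1,\dots,S_m$.
\item Guess the numbers $a_i=w(\lfloor k_i/w\rfloor-1)$, which satisfy
$k_i-2w<a_i\le k_i-w$. Let $P_i$ be the first $a_i$ rows of $G$, and $Q_i$
the next $3w$ rows, with all columns outside bucket $i$ set to zero. Stack
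the $P_i$ to form $P$, and the $Q_i$ to form $Q$. Put $t=k-\sum_ia_i$.

Restrict to the columns in $S$. Since $G$ is good, $P$ has independent rows,
so its kernel has dimension $t$. Since $a_i+3w>k_i+w$, the matrix $Q$ is
injective on this kernel. Both matrices are block diagonal, so the image of
the kernel has the form $U_1\oplus\dots\oplus U_m$.
\item Choose a matrix $T$ from Lemma~\ref{lem:global} that is injective on
this image.
\end{enumerate}

The matrix obtained by stacking $P$ and $TQ$ has $k+1$ rows and is injective
on $\FF_2^S$. Hence its row space exhibits every pattern on $S$. The union
of these row spaces over all possible choices is a universal set. Guesses
with some $a_i\notin[0,k_0-w]$, or with $t<0$, are skipped.

\subsection{Size of Construction III}

Steps 1, 2 and 4 have $k^{O(1)}$ options. For step 3, the Cauchy--Schwarz
inequality gives $\sum_i|k_i-k/m|\le\sqrt{mk}\le mw$. So the integers
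$e_i=\lfloor k_i/w\rfloor-\lfloor k/(mw)\rfloor$ satisfy $\sum_i|e_i|\le2m$.
They determine the $a_i$, and there are at most
$2^m\binom{3m}m=k^{O(1)}$ such integer vectors. Each row space has at most
$2^{k+1}$ elements. The size is therefore $2^kk^{O(1)}$ and the time is
$2^{O(k)}$. This proves Theorem~\ref{thm:universal}.

\subsection{Extension to Nearly Balanced Patterns}

We now prove Theorem~\ref{thm:balanced}. Assume that $\eta\le1/2$ and that
$d$ is large, so $\log W=\Theta(d)$. It suffices to take $n=d^2$ and obtain
size $Wd^{O_\eta(1)}$ in time polynomial in this bound. Indeed, the
parameters of Lemma~\ref{lem:speed} satisfy
$s'-r'\le d'^{1-\eta}+1\le d'^{1-\eta/2}$, so we can supply that lemma with
the construction for $\eta/2$.

The plan is to set a sparse set $U$ of coordinates to zero, and to use a
universal set on the rest. Define
\[
\phi_{A,B}(U)=\begin{cases}2^{-|(A\cup B)\setminus U|}&\mbox{if }
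U\cap A=\emptyset,\\0&\mbox{otherwise.}\end{cases}
\]
Let $\theta\le d^{-\eta}$ be $(s-r)/d$, rounded down to a multiple of
$2^{-\lceil3\log d\rceil}$. If $U$ contains each coordinate independently
with probability $\theta$, the mean of $\phi_{A,B}$ is
\[
\epsilon(A,B)=\Bigl(\frac{1-\theta}2\Bigr)^{|A|}
\Bigl(\frac{1+\theta}2\Bigr)^{|B|}.
\]
This is at least $1/(2W)$ when $|A|=r$ and $|B|=s$.

First consider pairs $(A',B')$ with at most $d^\eta$ elements in total. Draw
$U$ from a $\lceil d^\eta\rceil$-wise independent family of density $\theta$.
Then $Z=\phi_{A',B'}(U)/\epsilon(A',B')$ has mean $1$, and
\[
\E Z^2=(1-\theta)^{-|A'|}\Bigl(\frac{1+3\theta}{(1+\theta)^2}\Bigr)^{|B'|}
\le e^{2\theta d^\eta}<8 .
\]
Hence $\E\min(Z,d)\ge1-8/d$. There are $2^{O(\sqrt d\log d)}$ such pairs and
sets $U$. Apply Lemma~\ref{lem:sparse} to the functions $\min(Z,d)/d$ with
$\delta=d^{-2}$. We obtain sets $U_z$, indexed by $O(\log d)$ bits, over
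which every $Z$ has mean at least $1-9/d$.

Next let $m\in[d^{1-\eta/2},2d^{1-\eta/2})$ be a power of two, and take
$h:[n]\to[m]$ from a $\lceil4/\eta\rceil$-wise independent family. Fix
$(A,B)$. By (\ref{eq:tail}), a given bucket contains more than $d^\eta$
elements of $A\cup B$ with probability $O_\eta(d^{-2})$. So for some $h$ no
bucket does.

Give bucket $i$ a seed $z_i$, and let $U$ agree with $U_{z_i}$ on that
bucket. As a function of the seeds,
$F=\phi_{A,B}(U)=\prod_i\phi_{A_i,B_i}(U_{z_i})$ has mean at least
$(1-9/d)^m/(2W)\ge1/(4W)$. Fix up to $b=\lfloor\frac\eta4\log d\rfloor$ bits
of each seed per round. There are $L=O(1/\eta)$ rounds, and they are cheap
by Lemma~\ref{lem:cheap}(a), since $m2^b\log d=O(d)$.

By Lemma~\ref{lem:chain}, some tuple $\bj$ gives a set $U$ that avoids $A$
and for which $k=|(A\cup B)\setminus U|$ satisfies
\begin{equation}\label{eq:budget}
2^k|\bj|\le4W\Gamma^L .
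\end{equation}
For every $h$, every $r\le k\le d$ and every $\bj$ satisfying
(\ref{eq:budget}), output the $(n,k)$-universal set of
Theorem~\ref{thm:universal} with the coordinates in $U$ set to zero. One of
these vectors separates $(A,B)$.

For fixed $h$ and $k$ there are at most $4W\Gamma^{2L}2^{-k}$ tuples, and
each contributes $2^kd^{O(1)}$ vectors. The total is $Wd^{O_\eta(1)}$, and
the time is polynomial in this bound. This proves Theorem~\ref{thm:balanced}.

\appendix

\section{Technical Results for Section~\ref{sec:prelim}}

\paragraph{Proof of Lemma~\ref{lem:speed}.}
By Lemma~\ref{lem:hash}, the given family extends to a $(d^2,(r',s'))$-CFF
$\cal C$ of size $W(r',s')\Lambda d^{O(1)}$.

We use Alon's necklace theorem \cite{A87}. Suppose a row of beads has two
colors, and the number of beads of each color is divisible by $c$. Then it
can be cut in at most $2(c-1)$ places, and the pieces grouped into $c$ parts,
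so that each color is shared equally among the parts. Apply this to
$A,B\subseteq[d^2]$, after appending fewer than $c$ dummy beads of each
color. It follows that one of $d^{O(c)}$ fixed partitions of $[d^2]$ into $c$
parts has at most $r'$ elements of $A$ and at most $s'$ elements of $B$ in
each part.

For each such partition and each $c$-tuple of members of $\cal C$, output
the vector that follows the $i$th member on the $i$th part. This is a
$(d^2,(r,s))$-CFF. Increasing $r$ or $s$ by one multiplies $W$ by at most
$e(d+1)$, so $W(r',s')^c=W(cr',cs')\le W(r,s)d^{O(1)}$. A second use of
Lemma~\ref{lem:hash} gives the stated size and time. For universal sets,
use $c$ intervals that each contain at most $\lceil k/c\rceil$ of the $k$
coordinates.\qed

\paragraph{Proof of Lemma~\ref{lem:reduce}.}
Let $Q$ be the power of two with $s/(2r^2)<Q\le s/r^2$, and let
$s'=\lfloor s/Q\rfloor$. Then $Q>r^2$ and $Q^2>s/2\ge d/4$, so $Q^8\ge d^2$.
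Fix an injection $\iota:[d^2]\to\FF_Q^8$. By Lemma~\ref{lem:hash}, one of
$d^{O(1)}$ maps $g:[d^2]\to\FF_Q$ is injective on $A$. Put
\[
v_u=(1,g(u),\dots,g(u)^r,\iota(u))\in\FF_Q^{r+9},\qquad
X_{g,y}=\{u:\langle y,v_u\rangle=0\}.
\]
Suppose that $v_b$ is a linear combination of $(v_a)_{a\in A}$ for some
$b\in B$. Any $r+1$ distinct Vandermonde vectors of length $r+1$ are
independent. So $g(b)=g(a)$ for some $a\in A$, and the combination is $v_a$
itself. This contradicts $\iota(a)\ne\iota(b)$.

Thus, for a random $y$ orthogonal to $(v_a)_{a\in A}$, each $b\in B$ lies in
$X_{g,y}$ with probability $1/Q$. Some $X_{g,y}$ therefore contains $A$ and
at most $s'$ elements of $B$. For every $g$ and $y$, output the given CFF
with all coordinates outside $X_{g,y}$ set to zero. This is a
$(d^2,(r,s))$-CFF of size $d^{O(1)}Q^rW(r,s')\Lambda$.

Finally, for $t\ge r^2$ the number $W(r,t)=(t/r)^r(1+r/t)^{r+t}$ lies between
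$(et/r)^r$ and $e(et/r)^r$. Hence $Q^rW(r,s')\le eW(r,s)$.\qed

\paragraph{Proof of Lemma~\ref{lem:sparse}.}
This is the standard method of pessimistic estimators \cite{R88}. Choose
each $\omega_j$ in turn to minimize
\[
\sum_{g\in\cG}\prod_{i\le j}
\Bigl(1+\frac\delta2\bigl(\E g-g(\omega_i)\bigr)\Bigr).
\]
A uniform choice preserves this sum on average, so it never exceeds $|\cG|$.
Since $\ln(1+x)\ge x-x^2$ for $|x|\le1/2$, every $g$ satisfies
\[
\frac\delta2\sum_{i\le N}\bigl(\E g-g(\omega_i)\bigr)
\le\ln|\cG|+\frac{N\delta^2}4\le\frac{N\delta^2}2 .
\]
Dividing by $N\delta/2$ gives the claim.\qed

\end{document}
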